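\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\define}[1]{\textbf{\boldmath #1}}
\newcommand{\VR}{\mathsf{VR}}
\newcommand{\dGH}{d_{\mathrm{GH}}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\into}{\hookrightarrow}
\newcommand{\cB}{\overline{B}}
\newcommand{\cF}{\mathcal{F}}

\title{The Vietoris--Rips Complexes of a Space\\ with Curvature Bounded Below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The theorems of Hausmann and Latschev recover the homotopy type of a closed Riemannian manifold from one Vietoris--Rips complex of a nearby metric space. Their quantitative versions depend on the convexity radius, and their extensions to singular geodesic spaces assume an upper curvature bound. We prove both theorems for compact Alexandrov spaces with curvature bounded below, with constants that depend only on dimension and volume. If the curvature is at least $-1$ and unit balls have normalized volume at least $v$, then reconstruction succeeds at every scale $s \le cv$, under Gromov--Hausdorff noise less than $(cv)^2 s$, where $c$ is an explicit dimensional constant. Both powers of $v$ are optimal. It follows that two such spaces at Gromov--Hausdorff distance less than $cv$ are homotopy equivalent, which is also optimal. The proof moves each simplex by its own $1$-Lipschitz deformation. These deformations come from strongly concave functions, which we construct by optimal transport.
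\end{abstract}

\section{Introduction}

\subsection{Background}

Let $M$ be a closed Riemannian manifold. Hausmann \cite{hausmann} proved that the Vietoris--Rips complex $\VR(M)(s)$ is homotopy equivalent to $M$ when $s$ is small. Latschev \cite{latschev} proved that the same is true of $\VR(Y)(s)$, for any metric space $Y$ close enough to $M$ in the Gromov--Hausdorff distance. Since $Y$ may be a finite sample with errors in its distances, this is a basic justification for the use of Vietoris--Rips complexes in data analysis.

To apply it, one has to know how small $s$ and the noise must be. The available answers involve the convexity radius, and usually an upper bound on curvature \cite{lim-memoli-okutan, majhi, komendarczyk-majhi-tran, memoli-wang}. They do not apply to the surface of a cube with its intrinsic metric. If the corners of the cube are rounded, they apply only at scales that tend to zero with the size of the rounding.

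The natural setting for such examples is the class of Alexandrov spaces with curvature bounded \emph{below}. It contains all closed Riemannian manifolds, their quotients by compact groups of isometries, and the boundaries of convex bodies. By work of Grove--Petersen \cite{grove-petersen} and its extensions, a lower curvature bound and a lower volume bound already control the homotopy type. This leads to the following problem.

\begin{quote}
\emph{Do the theorems of Hausmann and Latschev hold for spaces with curvature bounded below? If so, can the admissible scale and noise be bounded in terms of dimension and volume alone, and what are the right bounds?}
\end{quote}

To our knowledge, the first question has been open, and the second has been open even for smooth manifolds. We answer both, up to dimensional constants.

\subsection{Homotopy inference under a lower curvature bound}

Throughout, $X$ is a compact $n$-dimensional Alexandrov space with curvature at least $-1$, where $n \ge 1$. It may have boundary. Any other lower curvature bound reduces to this one by rescaling. Let $V_n$ be the volume of the unit ball in hyperbolic $n$-space, and put
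\[
  v(X) = \inf_{p \in X} \frac{\vol B(p,1)}{V_n} \in (0,1],
  \qquad c = 6^{-n-10}.
\]

\begin{theorem} \label{main}
Let $0 < v \le v(X)$ and $0 < s \le cv$. If $Y$ is any metric space with
\[
  \dGH(X,Y) < (cv)^2 s,
\]
then $\VR(Y)(s) \simeq X$. Moreover, for $s \le s' \le cv$ the inclusion $\VR(Y)(s) \into \VR(Y)(s')$ is a homotopy equivalence.
\end{theorem}

The case $Y = X$ is Hausmann's theorem on the whole interval $(0, cv]$. Comparing two spaces on this interval gives a statement that does not mention simplicial complexes.

\begin{corollary} \label{stability}
Let $X$ and $X'$ be compact $n$-dimensional Alexandrov spaces with curvature at least $-1$ and $v(X), v(X') \ge v$. If $\dGH(X,X') < cv$, then $X \simeq X'$.
\end{corollary}

We have not optimized $c$. Apart from its value, the bounds on the scale, on the noise, and on $\dGH(X,X')$ are all best possible in every dimension $n \ge 2$; see Theorem~\ref{sharp}.

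Our starting point is the tool with which Rolle \cite{rolle} computes the degree-Rips complexes of an annulus: a deformation retraction through $1$-Lipschitz maps induces a homotopy equivalence of Vietoris--Rips complexes. This is a form of Hausmann's crushing principle \cite[Prop.~2.2]{hausmann}. It cannot be applied directly here, since a closed manifold does not deformation retract to a proper subset, and a finite sample does not deform at all. We therefore let the deformation depend on the point of the Vietoris--Rips complex that is being moved. It then needs to be defined only near one simplex, and if it contracts distances fast enough, its values can be rounded back to $Y$.

Such deformations come from strongly concave functions. Our main geometric result, Proposition~\ref{concave}, says that every ball of radius $r \lesssim v$ carries a $1$-Lipschitz function with $f'' \lesssim -v/r$.

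\subsection{Related work}

Quantitative versions of Latschev's theorem for manifolds are due to Lim--M\'emoli--Okutan \cite{lim-memoli-okutan} and Majhi \cite{majhi}. Komendarczyk--Majhi--Tran \cite{komendarczyk-majhi-tran} treat spaces with curvature bounded above. Oudot--Waas \cite{oudot-waas} prove a persistent version and survey the known extensions. M\'emoli--Wang \cite{memoli-wang} show that the Vietoris--Rips filtration of a compact metric space changes only at critical values of the diameter function, and that on a manifold the positive critical values are at least the convexity radius.

Strongly concave functions on small balls in Alexandrov spaces were constructed by Perelman \cite{perelman-morse}, and developed further by Kapovitch \cite{kapovitch}. Mitsuishi--Yamaguchi \cite{mitsuishi-yamaguchi-good} use their gradient flows to build good covers. Fujioka--Mitsuishi--Yamaguchi \cite{fujioka-mitsuishi-yamaguchi} obtain uniform versions and Lipschitz homotopy equivalences. These constructions average functions of distances to nearby points. We use a different construction in order to get the first power of $v$. With some positive threshold in place of $cv$, Corollary~\ref{stability} is known \cite{grove-petersen, petersen, fujioka-mitsuishi-yamaguchi}; the new point is that the threshold is linear in $v$.

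Several other ideas are borrowed. Moving the points with the lowest function values first is modelled on Sharafutdinov's retraction \cite{sharafutdinov}, and moving sample points a few at a time goes back to Latschev \cite{latschev}. Using volume to exclude critical configurations is the method of Grove--Petersen \cite{grove-petersen}. For volume estimates along transport rays see \cite{cabre, cms}.

\section{Preliminaries}

We write $|xy|$ for distance, and $B(p,r)$ and $\cB(p,r)$ for open and closed balls. A \define{segment} is a shortest path, parametrized by arclength.

\begin{definition}
For a metric space $Y$ and $s > 0$, the simplices of the \define{Vietoris--Rips complex} $\VR(Y)(s)$ are the finite non-empty subsets of $Y$ with diameter less than $s$.
\end{definition}

We identify a complex with its geometric realization, and write its points as $\mu = \sum_y \mu_y \, y$. We use the \emph{two-out-of-six property}: if $A \to B \to C \to D$ are maps such that $A \to C$ and $B \to D$ are homotopy equivalences, then all three maps are homotopy equivalences.

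\begin{definition}
An \define{$\epsilon$-approximation} is a map $Y \to X$, written $y \mapsto \bar y$, such that $\bigl| |\bar y \bar y'| - |yy'| \bigr| < \epsilon$ for all $y, y'$, and the balls $B(\bar y, \epsilon)$ cover $X$. A partition of unity $(\rho_y)$ subordinate to a finite subcover defines a \define{rounding map} $\rho(x) = \sum_y \rho_y(x)\, y$.
\end{definition}

Thus each vertex $y$ that occurs in $\rho(x)$ satisfies $|\bar y x| < \epsilon$. If $\dGH(X,Y) < \epsilon/2$, then there is a correspondence of distortion less than $\epsilon$, and hence an $\epsilon$-approximation.

We need the following standard facts about $X$ \cite{bgp, akp}. Here $\vol$ is $n$-dimensional Hausdorff measure.

\begin{enumerate}
\item[(A1)] Segments do not branch, and adjacent angles sum to $\pi$. The distance between the ends of a hinge is at most the distance for the hinge with the same sides and angle in the hyperbolic plane.
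\item[(A2)] Along any segment in $\cB(z,2)$, the function $x \mapsto \frac12 |xz|^2$ has second derivative at most $3$, in the sense of distributions.
\item[(A3)] For $r \le 1$ we have $\vol \cB(p,r) \le V_n r^n$.
\item[(A4)] Let $0 < r \le 1$, and let $C \subseteq \cB(x,2)$ be compact. Let $Z_r(x,C)$ be the compact set of points lying a fraction $r$ of the way along some segment from $x$ to a point of $C$. Then $\vol Z_r(x,C) \ge (r/2)^n \vol C$.
\end{enumerate}

The constant in (A2) comes from $2 \coth 2 < 3$. For (A4), triangle comparison and $\sinh 2 < 4$ show that the map sending a point of $Z_r(x,C)$ to the end of its segment is $(2/r)$-Lipschitz. We also use that $X$ is locally contractible \cite{perelman-morse, mitsuishi-yamaguchi-lipschitz}. Being compact and finite-dimensional, it is therefore an absolute neighbourhood retract.

\begin{definition}
Let $\lambda > 0$. A function $f$ on $U \subseteq X$ is \define{$\lambda$-strongly concave} if $t \mapsto f(\gamma(t)) + \frac{\lambda}{2} t^2$ is concave for every segment $\gamma$ in $U$.
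\end{definition}

Let $f$ be $1$-Lipschitz and $\lambda$-strongly concave on an open set $U$. We recall the basic properties of its gradient curves \cite{petrunin, akp}. From each $x \in U$ there starts a unique gradient curve $\alpha = \alpha_x$. It is $1$-Lipschitz, and it is defined until it leaves $U$. For a fixed point $x'$, the function $D(t) = |\alpha(t)\, x'|^2$ satisfies
\begin{equation} \label{one-curve}
  D' \le 2\bigl( f(\alpha(t)) - f(x') \bigr) - \lambda D .
\end{equation}
If $\beta$ is a gradient curve of another such function $g$, then $D(t) = |\alpha(t)\, \beta(t)|^2$ satisfies
\begin{equation} \label{two-curves}
  D' \le 4 \sup_U |f-g| - 2\lambda D ,
\end{equation}
which is the sum of two instances of \eqref{one-curve}. Both inequalities hold for almost every $t$, provided the segments joining the two points lie in $U$. In particular, gradient curves depend continuously on the function.

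\section{Lipschitz deformations of a Vietoris--Rips complex}

This section reduces Theorem~\ref{main} to the existence of concave functions on small balls. We do not ask that these functions have a maximum in the ball, or that the functions on different balls are compatible.

\begin{definition}
Let $0 < \theta \le \frac12$ and $s > 0$. We say that $X$ has \define{concavity $\theta$ at scale $s$} if every ball $B(p,16s)$ carries a $1$-Lipschitz, $(\theta/s)$-strongly concave function.
\end{definition}

\begin{proposition} \label{deformation}
Suppose that $X$ has concavity $\theta$ at scale $s$, and that there is an $\epsilon$-approximation $Y \to X$ with $\epsilon \le \theta^2 s / 512$. Then the inclusion $\VR(Y)(u) \into \VR(Y)(s)$ is a homotopy equivalence for all $u \in [(1 - \theta/4)s, \, s]$.
\end{proposition}

\begin{remark}
One cannot simply start all vertices of a simplex along the gradient flow at once. To replace a vertex by its rounded image, we must pass through simplices that contain both old and new vertices. A vertex that has moved may be too far from one that has not. We avoid this by delaying each vertex according to its function value.
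\end{remark}

Put $\lambda = \theta/s$ and $\eta = \theta s/8$. Given a $1$-Lipschitz, $\lambda$-strongly concave function $f$ on an open set $U$, and a level $\ell \in \mathbb{R}$, define
\[
  \tau(x) = \max\{\ell - f(x), 0\}, \qquad \Phi(x) = \alpha_x(\tau(x)) .
\]
The next lemma shows that $\Phi$ is $1$-Lipschitz for each $\ell$, and gives the extra estimate needed for rounding.

\begin{lemma} \label{delay}
Suppose that $\alpha_x([0,\tau(x)])$, $\alpha_{x'}([0,\tau(x')])$, and all segments between these sets lie in $U$.
\begin{enumerate}
\item[(a)] We have $|\Phi(x)\,\Phi(x')| \le e^{-\lambda \min\{\tau(x), \tau(x')\}} |xx'|$.
\item[(b)] If $\tau(x') \le 2\eta$, then $|\Phi(x)\, x'|^2 - \frac12 s^2 \le e^{-\lambda \tau(x)} \bigl( |xx'|^2 - \frac12 s^2 \bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $f$ and $\alpha_x$ are $1$-Lipschitz, so $f(\alpha_x(t)) \le f(x) + t$.

For (a), we may assume that $\tau(x) \ge \tau(x')$ and $\tau(x) > 0$. Then $\tau(x) - \tau(x') \le f(x') - f(x)$. So $f(\alpha_x(t)) \le f(x')$ for $t \le \tau(x) - \tau(x')$, and by \eqref{one-curve} the distance from $\alpha_x(t)$ to $x'$ does not increase during this time. Now let both points flow for the remaining time $\tau(x')$, and apply \eqref{two-curves} with $g = f$.

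For (b), we may assume that $\tau(x) > 0$. For $t \le \tau(x)$ we have $f(\alpha_x(t)) \le \ell \le f(x') + 2\eta$. So \eqref{one-curve} gives $D' \le 4\eta - \lambda D = -\lambda (D - \frac12 s^2)$, and we integrate.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{deformation}]
For each $y \in Y$ choose a $1$-Lipschitz, $\lambda$-strongly concave function $f_y$ on $B(\bar y, 16s)$ with $f_y(\bar y) = 0$. Let $\mu$ be a point of a closed simplex $\sigma$ of $\VR(Y)(s)$. The function
\[
  f_\mu = \sum_y \mu_y f_y
\]
is $1$-Lipschitz and $\lambda$-strongly concave on $U = \bigcap_{y \in \sigma} B(\bar y, 16s)$. For $y, y' \in \sigma$ we have $|\bar y \bar y'| < 2s$, and therefore $|f_\mu(\bar y)| \le 2s$.

For $\ell \in [-2s, 3s]$, form $\tau$ and $\Phi$ using $f_\mu$ and $\ell$. Then $\tau(\bar y) \le 5s$ for $y \in \sigma$. The gradient curves we use therefore stay within $7s$ of every $\bar y'$ with $y' \in \sigma$, and the segments between them stay within $14s$. So Lemma~\ref{delay} applies.

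Choose a rounding map $\rho$, and a continuous function $\chi \colon [0,\infty) \to [0,1]$ that is $0$ on $[0,\eta]$ and $1$ on $[2\eta, \infty)$. Define
\[
  H(\mu,\ell) = \sum_y \mu_y \Bigl[ \bigl(1 - \chi(\tau(\bar y))\bigr)\, y + \chi(\tau(\bar y))\, \rho(\Phi(\bar y)) \Bigr].
\]
This does not depend on the choice of $\sigma$ containing $\mu$. On $\sigma \times [-2s,3s]$ it involves finitely many vertices, and their coefficients are continuous by \eqref{two-curves}.

We claim that if $u \in [\frac78 s, s]$ and $\sigma$ has diameter less than $u$, then $H(\mu,\ell) \in \VR(Y)(u)$. An old vertex $y$ contributes to the sum only if $\tau(\bar y) \le 2\eta$. The new vertices of $\rho(\Phi(\bar y))$ contribute only if $\tau(\bar y) \ge \eta$. Two old vertices are at distance less than $u$. To treat the remaining pairs, let $y, y' \in \sigma$, possibly equal, with $\tau(\bar y) \ge \eta$. Let $x'$ be either $\bar y'$ with $\tau(\bar y') \le 2\eta$, or $\Phi(\bar y')$ with $\tau(\bar y') \ge \eta$. Put $k = e^{-\lambda\eta} = e^{-\theta^2/8}$. Note that
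\[
  |\bar y \bar y'| < u + \epsilon, \qquad (u+\epsilon)^2 - \tfrac12 s^2 \ge \tfrac14 s^2, \qquad 1 - k \ge \tfrac{1}{16}\theta^2 .
\]
In either case Lemma~\ref{delay} gives
\begin{align*}
  |\Phi(\bar y)\, x'|^2
  &\le \tfrac12 s^2 + k \bigl( (u+\epsilon)^2 - \tfrac12 s^2 \bigr) \\
  &\le (u+\epsilon)^2 - \tfrac{1}{64}\theta^2 s^2
  \;\le\; (u+\epsilon)^2 - 8s\epsilon
  \;\le\; (u - 3\epsilon)^2 .
\end{align*}
Rounding displaces each point by less than $\epsilon$, and passing from $X$ to $Y$ changes the distance by less than $\epsilon$. So the corresponding vertices of $Y$ are at distance less than $u$, which proves the claim.

Thus $H$ is a homotopy of $\VR(Y)(s)$ that preserves $\VR(Y)(u)$ for every $u \in [\frac78 s, s]$. At $\ell = -2s$ it is the identity. At $\ell = 3s$ we have $\tau(\bar y) \ge s \ge 2\eta$ for all $y \in \sigma$, so only new vertices contribute. By Lemma~\ref{delay}(a), their mutual distances are less than
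\[
  e^{-\theta}(s+\epsilon) + 3\epsilon \le (1 - \theta/2)s + 4\epsilon \le (1 - \theta/4)s .
\]
Since $(1-\theta/4)s \ge \frac78 s$, the map $H(-,3s)$ is a homotopy inverse to the inclusion in the statement.
\end{proof}

\begin{corollary} \label{hausmann-type}
Suppose that $X$ has concavity $\theta$ at every scale $s \le s_0$. Then $\VR(X)(s) \simeq X$ for $0 < s \le s_0$, and all inclusions between these complexes are homotopy equivalences.
\end{corollary}

\begin{proof}
The identity of $X$ is an $\epsilon$-approximation for every $\epsilon > 0$. So the statement about inclusions follows by applying Proposition~\ref{deformation} finitely many times.

Embed $X$ isometrically in a Banach space, and let $g$ be a retraction of a neighbourhood onto $X$. Given $s \le s_0$, choose $0 < u \le s/4$ so small that $g(\xi)$ is defined and $|g(\xi)\, x| < s/4$ whenever $x \in X$ and $\|\xi - x\| < u$. Define $\pi \colon \VR(X)(u) \to X$ by evaluating a convex combination in the Banach space and applying $g$. Let $\rho$ be a rounding map for the identity, with $\epsilon = u/2$. Consider
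\[
  X \xrightarrow{\ \rho\ } \VR(X)(u) \xrightarrow{\ \pi\ } X \xrightarrow{\ \rho\ } \VR(X)(s) .
\]
Applying $g$ to straight lines shows that $\pi\rho$ is homotopic to the identity. The vertices of $\mu$ and of $\rho\pi(\mu)$ together span a simplex of $\VR(X)(s)$, so $\rho\pi$ is homotopic to the inclusion. The two-out-of-six property finishes the proof.
\end{proof}

\section{Concave functions from volume}

We now construct the concave functions, and then prove Theorem~\ref{main}. Put $a = 2^{-15} 6^{-n}$.

\begin{proposition} \label{concave}
If $0 < v \le v(X)$ and $0 < r \le av$, then every ball $\cB(p,r)$ carries a $1$-Lipschitz, $(av/r)$-strongly concave function.
\end{proposition}

The idea is as follows. By duality, it is enough to find a function that is strongly concave on average, with respect to a given weighting of short segments. We transport the weights optimally to the uniform measure on $\cB(p,1)$, and take the potential. Each short segment is assigned a cell in $\cB(p,1)$, which we shrink by the factor $r$ towards a point of the segment. If the potential is nearly affine on the segment, then varying this point produces many disjoint copies of the cell. All copies lie in $\cB(p,3r)$, and there is room for this to happen only for half of the total weight.

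Write $q(x,z) = \frac12 |xz|^2$. Disjointness will come from the following version of Mather's shortening lemma \cite[Ch.~8]{villani}.

\begin{lemma} \label{crossing}
Let $0 < r \le \frac12$. Take segments from $x$ to $z$ and from $x'$ to $z'$, of lengths at most $2$. If the points a fraction $r$ of the way along them coincide, then
\[
  q(x,z) + q(x',z') - q(x,z') - q(x',z) \ge \frac{|xx'|^2}{64 r} .
\]
\end{lemma}

\begin{proof}
Consider a hyperbolic hinge with sides $b, b' \le 2$ and angle $\omega$. The distance $d$ between its ends satisfies
\[
  \cosh d = \cosh(b-b') + \sinh b \sinh b' \,(1 - \cos\omega) = \cosh(b+b') - \sinh b \sinh b' \,(1 + \cos\omega).
\]
The derivative of $t \mapsto \cosh\sqrt{t}$ lies in $[\frac12, 4]$ on $[0,16]$, and $b \le \sinh b \le 2b$. Hence
\[
  d^2 \le (b-b')^2 + 8bb'(1 - \cos\omega), \qquad d^2 \le (b+b')^2 - \tfrac14 bb'(1 + \cos\omega) .
\]
By (A1), both inequalities hold for hinges in $X$. If a side has length zero, they hold for any $\omega$.

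Let $L = |xz|$ and $L' = |x'z'|$. Let $\omega$ be the angle at the common point between the directions to $x$ and to $x'$. The angles between the directions to $x$ and $z'$, and to $x'$ and $z$, are both $\pi - \omega$. So
\begin{align*}
  |xx'|^2 &\le r^2 \bigl[ (L-L')^2 + 8LL'(1-\cos\omega) \bigr], \\
  |xz'|^2 + |x'z|^2 &\le L^2 + L'^2 - r(1-r)\bigl[ 2(L-L')^2 + \tfrac12 LL'(1-\cos\omega) \bigr].
\end{align*}
The second bracket is at least $\frac{1}{16}$ times the first, and $1 - r \ge \frac12$. The lemma follows.
\end{proof}

Fix $p$, $v$ and $r$ as in Proposition~\ref{concave}, and put
\[
  \Lambda = 16av/r, \qquad \text{so that} \qquad \Lambda \ge 16 \quad\text{and}\quad \Lambda r < \tfrac{1}{512}.
\]
Let $\cF$ be the set of $2$-Lipschitz functions $f$ on $\cB(p,r)$ with $f(p) = 0$ and $(f \circ \gamma)'' \le 3$ for every segment $\gamma$ in $\cB(p,r)$. This set is convex, and it is compact in the uniform norm.

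\begin{lemma} \label{second-differences}
Let $h > 0$, and let $\gamma_1, \dots, \gamma_N \colon [-h,h] \to \cB(p,r)$ be segments whose midpoints $x_i = \gamma_i(0)$ satisfy $|x_i x_j| \ge h$ for $i \ne j$. Write
\[
  \Delta_i(f) = \frac{2f(x_i) - f(\gamma_i(h)) - f(\gamma_i(-h))}{h^2} .
\]
Then there is $f \in \cF$ with $\Delta_i(f) \ge \Lambda/4$ for all $i$.
\end{lemma}

\begin{proof}
The image of $\cF$ under $(\Delta_1, \dots, \Delta_N)$ is compact and convex. If it misses $[\Lambda/4, \infty)^N$, then the two sets are strictly separated by a linear functional with non-negative coefficients, which we may perturb to be positive. So it suffices to show that, for any positive weights $w_i$ with sum $1$, there is $f \in \cF$ with $\sum_i w_i \Delta_i(f) \ge \Lambda/4$.

We begin by defining $f$. Let $B = \cB(p,1)$, and let $\nu$ be the normalized volume on $B$. The continuous function
\[
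  (\varphi_1, \dots, \varphi_N) \longmapsto \sum_i w_i \varphi_i + \int_B \min_j \bigl( q(x_j,z) - \varphi_j \bigr)\, d\nu(z)
\]
is unchanged when a constant is added to all $\varphi_i$. It is at most $2 + \sum_i w_i\varphi_i$ when $\max_i \varphi_i = 0$. So it attains its maximum. Fix a maximizer, and put
\[
  \psi(z) = \max_j \bigl( \varphi_j - q(x_j,z) \bigr), \qquad C_i = \{ z \in B : \psi(z) = \varphi_i - q(x_i,z) \} .
\]
The cells $C_i$ are compact, and they may overlap. The right derivative of the maximized function with respect to $\varphi_i$ is $w_i - \nu(C_i)$. Hence $\nu(C_i) \ge w_i$, and
\begin{equation} \label{cell-volume}
  \vol C_i \ge w_i \, v V_n .
\end{equation}
Now define
\[
  f(x) = \min_{z \in B} \bigl( q(x,z) + \psi(z) \bigr), \qquad G(x,z) = q(x,z) + \psi(z) - f(x) \ge 0 .
\]
After adding a constant to all $\varphi_i$ we have $f(p) = 0$, and then $f \in \cF$ by (A2). For every $z \in B$ we have $q(x_i,z) + \psi(z) \ge \varphi_i$, with equality on $C_i$. So $G(x_i,z) = 0$ for $z \in C_i$.

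Put $\Lambda_i = \Delta_i(f) + 3 \ge 0$, and call $i$ \emph{flat} if $\Lambda_i \le \Lambda$. We will show that the flat indices have total weight at most $\frac12$. This gives $\sum_i w_i \Delta_i(f) \ge \Lambda/2 - 3 \ge \Lambda/4$, as required.

We need two estimates for a flat index $i$. Consider the function $f(\gamma_i(t))$, together with the functions $q(\gamma_i(t), z) + \psi(z)$ for $z \in C_i$. The latter lie above the former, and touch it at $t = 0$. Subtract from all of them $\frac32 t^2$ and one common affine function, chosen so that the first function takes the value $0$ at $t = 0$ and the value $-\frac12 \Lambda_i h^2$ at $t = \pm h$. Each resulting function $k$ is concave, with $k(0) = 0$ and $k(\pm h) \ge -\frac12 \Lambda h^2$. Concavity gives $|k(t)| \le \frac12 \Lambda h |t|$ on $[-h,h]$. Comparing with the chords over $[-h,-h/2]$ and $[h/2,h]$, we see that $k$ is $2\Lambda h$-Lipschitz on $[-h/2,h/2]$. Taking differences, we obtain for all $z, z' \in C_i$:
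\begin{gather}
  G(\gamma_i(t), z) \le \Lambda h^2 \quad \text{for } |t| \le h, \label{small-gap} \\
  t \mapsto q(\gamma_i(t), z) - q(\gamma_i(t), z') \ \text{ is $4\Lambda h$-Lipschitz on } [-h/2, h/2]. \label{small-slope}
\end{gather}

For flat $i$ and $|t| \le h/4$, let
\[
  E_{i,t} = Z_r(\gamma_i(t), C_i) \subseteq \cB(p,3r) .
\]
Suppose that $E_{i,t}$ meets $E_{j,t'}$, and write $x = \gamma_i(t)$ and $x' = \gamma_j(t')$. By Lemma~\ref{crossing}, there are $z \in C_i$ and $z' \in C_j$ with
\begin{align*}
  \frac{|xx'|^2}{64r} &\le q(x,z) + q(x',z') - q(x,z') - q(x',z) \\
  &= G(x,z) + G(x',z') - G(x,z') - G(x',z) .
\end{align*}
If $i \ne j$, then $|xx'| \ge h/2$, while the last line is at most $2\Lambda h^2$ by \eqref{small-gap}. This contradicts $\Lambda r < \frac{1}{512}$. So $i = j$. Then $|xx'| = |t-t'|$, and \eqref{small-slope} bounds the right-hand side by $4\Lambda h |t-t'|$. It follows that $|t-t'| \le 256 \Lambda r h$.

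Choose at least $1/(1024\Lambda r)$ values of $t$ in $[-h/4,h/4]$, spaced $512\Lambda r h$ apart. For these values of $t$ and all flat $i$, the sets $E_{i,t}$ are pairwise disjoint. By (A4), \eqref{cell-volume} and (A3),
\[
  \frac{1}{1024 \Lambda r} \Bigl( \frac{r}{2} \Bigr)^n v V_n \sum_{i \text{ flat}} w_i \;\le\; \vol \cB(p,3r) \;\le\; V_n (3r)^n .
\]
So the flat indices have total weight at most $1024 \cdot 6^n \Lambda r / v = \frac12$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{concave}]
Say that $f \in \cF$ is \emph{good} on a segment $\gamma$ if $(f \circ \gamma)'' \le -\Lambda/4$. This is a closed condition on $f$. If $f$ is good on every segment in $\cB(p,r)$, then $f/2$ is the function we want. Since $\cF$ is compact, it suffices to treat finitely many segments.

Suppose first that these segments are pairwise disjoint. Let $h$ be smaller than their mutual distances, and place a grid of spacing $h$ on each of them. Apply Lemma~\ref{second-differences} to the subsegments spanned by three consecutive grid points. We obtain $f_h \in \cF$ such that $f_h(\gamma(t)) + \frac{\Lambda}{8} t^2$ is concave on the grid of each segment $\gamma$. Any limit point of the $f_h$ as $h \to 0$ is good on all the segments.

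In general, since segments do not branch, two segments that meet do so in a subsegment, in one point, or in their two endpoints. So after finitely many points are removed, the union of our segments is a disjoint union of finitely many open subsegments. Exhaust these by compact subsegments, apply the first case, and pass to a limit point $f \in \cF$. On each original segment $\gamma$ we then have $(f \circ \gamma)'' \le -\Lambda/4$ outside a finite set. The measure $(f \circ \gamma)''$ has no positive atoms, because $f \in \cF$. So $f$ is good on $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $\theta = av/16$. Since $6^{10} > 2^{25}$, we have $cv \le \theta/64$. By Proposition~\ref{concave}, the space $X$ has concavity $\theta$ at every scale in $(0,\theta]$. So Corollary~\ref{hausmann-type} applies with $s_0 = \theta$.

There is an $\epsilon$-approximation $Y \to X$ with $\epsilon = 2(cv)^2 s \le \theta^2 s/2048$. Proposition~\ref{deformation} therefore applies at every scale in $[s/2, \theta]$. It follows that all inclusions between the complexes $\VR(Y)(u)$ with $u \in [s/2,\theta]$ are homotopy equivalences. This proves the second statement.

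For $x \in X$ choose $j(x) \in Y$ whose image in $X$ is at distance less than $\epsilon$ from $x$. For any $u > 0$, the maps $j$ and $y \mapsto \bar y$ induce simplicial maps
\begin{equation} \label{interleaving}
  \VR(X)(u) \to \VR(Y)(u + 3\epsilon) \to \VR(X)(u + 4\epsilon) \to \VR(Y)(u + 7\epsilon) .
\end{equation}
The composite of any two consecutive maps is contiguous to the inclusion, and hence homotopic to it. Take $u = s - 7\epsilon \ge s/2$. Then both inclusions are homotopy equivalences. By the two-out-of-six property, $\VR(Y)(s) \simeq \VR(X)(u) \simeq X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{stability}]
Use \eqref{interleaving} with $Y = X'$ and $u = \epsilon = 2cv$. All four scales are at most $16cv \le \theta$. So Corollary~\ref{hausmann-type} applies to both $X$ and $X'$ at these scales, and we conclude in the same way.
\end{proof}

\section{Thin tori and thin cones}

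It remains to show that the powers of $v$ cannot be improved. The scale is limited by a short closed geodesic, and the noise is limited by a cone point of small angle.

\begin{theorem} \label{sharp}
For each $n \ge 2$ there is a constant $C$ such that each of the following occurs for spaces $X$ with $v = v(X)$ arbitrarily small.
\begin{enumerate}
\item[(a)] We have $\VR(X)(s) \not\simeq X$ for all $s \ge Cv$.
\item[(b)] There is a closed flat $n$-manifold $X' \not\simeq X$ with $v(X') \ge v/C$ and $\dGH(X,X') \le Cv$.
\item[(c)] For every $s \le cv$ there is a metric space $Y$ with $\dGH(X,Y) \le Cv^2 s$ and $\VR(Y)(s) \not\simeq X$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\beta > 0$ be small, and let $T^k = \mathbb{R}^k/\mathbb{Z}^k$. The Alexandrov spaces below have non-negative curvature, bounded diameter, and volume comparable to $\beta$. By the Bishop--Gromov inequality, their values of $v$ are comparable to $\beta$, with constants depending only on $n$.

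For (a), let $X$ be the product of $T^{n-1}$ with a circle of length $\beta$. Sampling loops finely defines a homomorphism $\pi_1 X \to \pi_1 \VR(X)(s)$. It is surjective, because each edge can be subdivided along a segment; see also \cite{virk}. For $s > \beta/3$ it kills the short circle, which is represented by the boundary of a $2$-simplex. So $\pi_1 \VR(X)(s)$ is generated by $n-1$ elements, unlike $\pi_1 X = \mathbb{Z}^n$.

For (b), keep the same $X$. Let $X'$ be the product of $T^{n-2}$ with a flat Klein bottle that fibres over $T^1$ with fibres of length $\beta$. Both spaces are within $\beta$ of $T^{n-1}$, and their fundamental groups differ.

For (c), let $S$ be the double of a flat isosceles triangle with legs of length $1$ and apex angle $\beta/2$, and let $X = S \times T^{n-2}$. The ball of radius $\frac12$ about the apex of $S$ is a flat cone of total angle $\beta$. Considering a unit ball of $X$ centred over the apex shows that $v \le n\beta$. Given $s \le cv$, put
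\[
  u = \frac{s}{1+\beta^2}, \qquad R = \frac{u}{\sin(\beta/3)} < \frac14 .
\]
Take three equally spaced points $a_1, a_2, a_3$ at distance $R$ from the apex, in one slice $S \times \{*\}$. Their mutual distances are $u/\cos(\beta/6)$, which lies strictly between $u$ and $s$.

No point of $X$ is at distance less than $u$ from all three $a_i$. It suffices to check this in the conical part of $S$. There, the angular distance from any point to some $a_i$ lies in $[\beta/3, \beta/2]$, so its distance to that $a_i$ is at least $R\sin(\beta/3) = u$.

Let $Y$ have the same points as $X$. Define its metric by adding $s-u$ to the distance between any two distinct points, unless both belong to $\tau = \{a_1,a_2,a_3\}$. The triangle inequality holds, since if two sides of a triangle are left unchanged, so is the third. We have $\dGH(X,Y) \le s - u \le \beta^2 s$.

The complex $K = \VR(Y)(s)$ has the edges of $\VR(X)(u)$ and the three edges of $\tau$. Thus
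\[
  \VR(X)(u) \subseteq K \subseteq \VR(X)(s) .
\]
By Theorem~\ref{main} the composite is a homotopy equivalence, so the first inclusion is injective on rational homology.

We have seen that $\tau$ is a maximal simplex of $K$. So the cochain dual to $\tau$ is a $2$-cocycle, and it vanishes on $\VR(X)(u)$. On the other hand, $\tau$ has coefficient $1$ in a $2$-cycle of $K$. Indeed, each edge of $\tau$ spans a $2$-simplex with the midpoint of the corresponding segment. The resulting hexagon lies in $\VR(X)(u)$, and it bounds there, as one sees by finely triangulating the disc about the apex that the three segments enclose. So $H_2(\VR(X)(u);\mathbb{Q}) \to H_2(K;\mathbb{Q})$ is not surjective, and $K$ has a larger second Betti number than $X$.
\end{proof}

For any given $s$, the example in (c) can be made smooth. One rounds the three vertices of $S$, keeping the curvature non-negative and changing distances by much less than $\beta^2 s$, and uses the same $Y$.

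\section{Conclusions}

Under a lower curvature bound, volume alone guarantees a range of scales and noise levels in which a Vietoris--Rips complex recovers the homotopy type. Corners, and regions of very large positive curvature, matter only through the volume they remove. In particular, any finite subset at Hausdorff distance less than $(cv)^3$ from $X$ recovers $X$ at scale $cv$.

The assumption on sectional curvature cannot be weakened to one on Ricci curvature. Perelman \cite{perelman-ricci} constructed closed $4$-manifolds with positive Ricci curvature, bounded diameter, volume bounded below, and arbitrarily large second Betti number. For fixed $s$, the inclusion $\VR(M)(s/2) \into \VR(M)(s)$ factors up to homotopy through a complex on a net, whose size is bounded over this family. So the conclusion of Theorem~\ref{main} fails for some member of the family at any fixed scale.

Two questions remain. Our constant $c$ is exponentially small in $n$, and we do not know whether this is necessary. It would also be interesting to know whether the spaces in Corollary~\ref{stability} must be homeomorphic, with a threshold that is still linear in $v$.

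\end{document}
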